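\documentclass[a4paper, reqno, 12pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\def\ge{\geqslant}
\def\le{\leqslant}
\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CO}{\mathcal O}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[]{On the Ihara constant of the fields with two and three elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Ihara's constant satisfies $A(2) \ge 6/17$ and $A(3) \ge 3/5$. This improves the bounds $0.316999\ldots$ and $0.492876\ldots$ of Duursma and Mak. The curves form explicit Galois towers over the projective line, attached to Coxeter elements of the affine Weyl groups of type $\tilde E_7$ and $\tilde E_6$.
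\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} Let $N_q(g)$ be the largest number of rational points on a smooth, projective, geometrically connected curve of genus $g$ over $\BF_q$. Ihara \cite{Ih} introduced the constant
$$A(q)=\limsup_{g \to \infty} N_q(g)/g.$$
Drinfeld and Vl\u adu\c t \cite{DV} showed that $A(q) \le \sqrt q-1$. When $q$ is a square, equality holds by \cite{Ih} and \cite{TVZ}, and Garcia and Stichtenoth \cite{GS} found explicit towers attaining it. No other value of $A(q)$ is known. For $q$ neither a square nor a prime, strong lower bounds are due to Zink \cite{Zi} and to Bassa, Beelen, Garcia and Stichtenoth \cite{BBGS}.

These constructions give nothing over a prime field. The recursive towers of Bassa and Ritzenthaler \cite{BR} cover the prime fields other than $\BF_2$ and $\BF_3$. For these two fields, the records have come from class field towers and the Golod--Shafarevich inequality. Serre \cite{Se} proved that $A(2) \ge 2/9$. This was raised to $81/317$ by Niederreiter and Xing \cite{NX}, to $97/376$ by Xing and Yeo \cite{XY} and to $39/129$ by Kuhnt \cite{Ku}. For $A(3)$, the successive bounds were $62/163$ in \cite{NX}, $8/17$ in \cite{Te} and \cite{AM}, and $12/25$ in \cite{HM}. Duursma and Mak \cite{DM} then obtained
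$$A(2) \ge 0.316999\ldots, \qquad A(3) \ge 0.492876\ldots.$$
These are the best published bounds we know of. We refer to \cite{Be} for a survey.

\subsection{} Our main result is the following.

\begin{theorem}\label{main}
We have $A(2) \ge 6/17=0.352941\ldots$ and $A(3) \ge 3/5$.
\end{theorem}

The upper bounds are $0.414\ldots$ and $0.732\ldots$, so in each case more than a third of the gap left by \cite{DM} is closed. Theorem \ref{main} comes from the following towers.

\begin{theorem}\label{tower}
Let $p \in \{2, 3\}$ and $F=\BF_p(x)$. There are finite Galois extensions $F_1 \subset F_2 \subset \cdots$ of $F$, of unbounded degree, in which three rational places of $F$ split completely, and such that the genus $g_n$ of $F_n$ satisfies
$$2 g_n-2 \le 17\, [F_n: F] \ \text{ if } p=2, \qquad 2 g_n-2 \le 10\, [F_n: F] \ \text{ if } p=3.$$
\end{theorem}

\subsection{} Let us describe the proof. The field $F_n$ is generated by a solution modulo $z^n$ of an equation $\sigma(Y)=Y \Phi$, where $\sigma$ is the Frobenius map and $\Phi$ is an explicit matrix over $F[z]$. This matrix is a product of simple root elements in a loop group, so it lies in the Iwahori double coset of a Coxeter element $w$.

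The element $w$ is straight, that is, $\ell(w^k)=k \ell(w)$ for all $k \ge 1$. This forces the tower to be infinite, and replaces the Golod--Shafarevich inequality. Straightness is detected by a $w$-invariant linear form on the affine root lattice. The same form measures the growth of the products $\Phi \sigma(\Phi) \cdots \sigma^k(\Phi)$ at a pole of $\Phi$, and this growth bounds the different of $F_n/F$ uniformly in $n$.

Two further points account for the constants. First, the entries of $\Phi$ along the arms of the Dynkin diagram come from rational normal curves. As a result, the pole of $\Phi$ at infinity is only apparent, and this place splits. Second, the diagram has an automorphism of order equal to the characteristic. This makes the largest terms in the ramification estimate vanish.

\subsection{} Several ingredients have a long history. Equations $\sigma(Y)=Y\Phi$ go back to Lang \cite{La}, and over $F[z]$ they define the Tate modules of Drinfeld modules and of Anderson's $t$-motives \cite{An}. Towers with wild ramification of bounded depth are used in \cite{Ku} and \cite{DM}. Bounding ramification by showing that solutions persist under a small perturbation is the method of Fontaine \cite{Fo} and Abbes--Saito \cite{AS}; Proposition \ref{different} is an elementary case of it. For straight elements and their role in Frobenius conjugacy in loop groups, see \cite{He} and \cite{HN}. The straightness of Coxeter elements is well known \cite{Sp}, and the linear form above is, up to sign, the defect of Dlab and Ringel \cite{DR}.

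We do not determine $A(2)$ or $A(3)$, and we do not claim that our choice of $\Phi$ is the best possible.

\section{Preliminary}

\subsection{} Throughout, $p \in \{2, 3\}$. If $p=2$ we consider the diagram $\tilde E_7$, which has a central vertex $c$ and arms with $3$, $3$ and $1$ vertices. If $p=3$ we consider $\tilde E_6$, which has a central vertex $c$ and three arms with $2$ vertices. In both cases there are $p$ long arms. Let $\theta$ be a diagram automorphism of order $p$ that permutes them cyclically.

Let $I$ be the set of $\theta$-orbits of vertices. Thus $I=\{c, s, 1, 2, 3\}$ if $p=2$ and $I=\{c, 1, 2\}$ if $p=3$. Here $s$ is the vertex of the short arm, and the orbit $j \in \{1,2,3\}$ consists of the $p$ vertices on the long arms at distance $j$ from $c$.

Let $Q=\oplus_a \BZ \alpha_a$ be the affine root lattice, with the invariant form normalized by $(\alpha_a, \alpha_a)=2$. By a {\it root} we mean a real or imaginary affine root. Let $\delta=\sum_a \delta_a \alpha_a$ be the minimal positive imaginary root. Its coefficients are
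$$(\delta_c, \delta_s, \delta_1, \delta_2, \delta_3)=(4, 2, 3, 2, 1) \ \text{ if } p=2, \qquad (\delta_c, \delta_1, \delta_2)=(3, 2, 1) \ \text{ if } p=3.$$
We write $a \sim b$ for adjacent vertices, so that $2 \delta_a=\sum_{b \sim a} \delta_b$. We fix one long arm and denote its simple roots by $\alpha_1, \alpha_2, \ldots$. For $i \in I$, let $r_i$ be the product of the commuting simple reflections attached to the vertices in $i$. It commutes with $\theta$.

\subsection{}\label{loop} Let $G$ be the simply connected Chevalley group of type $E_7$ if $p=2$ and $E_6$ if $p=3$. Let $V=\BZ^N$ be a minuscule representation, so $N=56$ or $27$. The ring $\End(V)[z^{\pm 1}]$ is graded by $Q$, with $z$ of weight $\delta$. For a real root $\gamma=\bar\gamma+m \delta$, put $E_\gamma=z^m e_{\bar \gamma}$, where $e_{\bar\gamma}$ belongs to a Chevalley basis. In a basis of weight vectors, the nonzero entries of $E_\gamma$ are $\pm z^m$, and $E_\gamma^2=0$.

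Write $E_a=E_{\alpha_a} \in \End(V)[z]$. By \cite[Theorem 7.4]{Kac}, the Lie algebra $\fn$ generated over $\BQ$ by the $E_a$ is the positive part of the affine Kac--Moody algebra. In particular, its weights are the positive roots, and it has an automorphism $\theta$ of order $p$ with $\theta(E_a)=E_{\theta(a)}$.

For $i \in I$ and $Z \in \End(V)[z]$, we set
$$u_i(t)=\prod_{a \in i} (1+t E_a)=\sum_{k \ge 0} t^k X_i^{(k)}, \qquad u_i(t) Z u_i(t)^{-1}=\sum_{k \ge 0} t^k D_i^{(k)}(Z).$$
Then $u_i(t+t')=u_i(t) u_i(t')$, and $X_i^{(k)}$ is the $k$-th elementary symmetric function of the $E_a$ with $a \in i$. The operator $D_i^{(k)}$ preserves $\End(V)[z]$. Over $\BQ$ it equals $(\ad X_i^{(1)})^k/k!$, so it preserves $\fn$ and commutes with $\theta$ there.

\subsection{}\label{lang} For a ring $R$ of characteristic $p$, let $\sigma$ be the endomorphism of $R[z]$ that fixes $z$ and raises the elements of $R$ to the $p$-th power. It acts entrywise on matrices. The {\it coefficients} of a matrix over $R[z]$ or $R[z]/(z^n)$ are the coefficients in $R$ of its entries.

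Let $F$ be a field of characteristic $p$ and $\Phi \in GL_N(F[z])$. By Lang's theorem \cite{La}, the map $Y \mapsto Y^{-1} \sigma(Y)$ on the connected algebraic group $R \mapsto GL_N(R[z]/(z^n))$ is a finite \'etale torsor under $GL_N(\BF_p[z]/(z^n))$. Hence the equation
\begin{equation}\label{eq}
\sigma(Y)=Y \Phi, \qquad Y \in GL_N(F^{\rm sep}[z]/(z^n))
\end{equation}
has a solution, unique up to left multiplication by this finite group. The coefficients of $Y$ generate a finite Galois extension $F_n$ of $F$, and $F_n \subset F_{n+1}$. We use two immediate properties.

(a) The fields $F_n$ do not change if $\Phi$ is replaced by $b \Phi \sigma(b)^{-1}$ with $b \in GL_N(F[z])$. Indeed, $Y$ is replaced by $Y b^{-1}$.

(b) Let $F=\BF_p(x)$ and let $P$ be a place with $\Phi \in GL_N(\CO_P[z])$. Then the torsor extends over $\CO_P$. So $P$ is unramified in $F_n$, and $Y^{\pm 1}$ are integral above $P$. If moreover $\Phi(P)=1$, the fiber at $P$ is the trivial torsor and $P$ splits completely.

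\subsection{}\label{taylor} We now turn to ramification. Let $K=\overline \BF_p((\varpi))$, with valuation $v(\varpi)=1$. Let $T: K \to K[[\epsilon]]$ be the Taylor homomorphism $f(\varpi) \mapsto f(\varpi+\epsilon)$.

Fix a real number $m>1$. For a finite extension $L$ of $K$, let $L\langle \epsilon \rangle$ be the ring of series $\sum a_j \epsilon^j$ with $v(a_j)+j m \to \infty$. It is complete for the Gauss valuation $v(\sum a_j \epsilon^j)=\min_j (v(a_j)+j m)$. We have $T(K) \subset K\langle \epsilon \rangle$ and
\begin{equation}\label{integral}
v(T(f)-f) \ge m \quad \text{ for } f \in \CO_K.
\end{equation}
The valuation of a matrix is the least valuation of its coefficients.

\begin{proposition}\label{different}
Let $\Phi=\phi_1 \cdots \phi_r$ with $\phi_l \in GL_N(K[z])$. Put $\phi_{l+r}=\sigma(\phi_l)$ for $l \ge 1$ and $\Pi_l=\phi_1 \cdots \phi_l$. Suppose that
$$v\big(\Pi_{l-1}\, \phi_l\, T(\phi_l)^{-1}\, \Pi_{l-1}^{-1}-1\big) \to \infty \quad \text{ as } l \to \infty.$$
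Then for every $n$, the different $\mathfrak D$ of the extension $L/K$ defined by \eqref{eq} satisfies $v(\mathfrak D) \le m$.
\end{proposition}

\begin{proof}
We work modulo $z^n$. Put $h_l=\Pi_l T(\Pi_l)^{-1}$. The hypothesis says that $h_l h_{l-1}^{-1} \to 1$. So $h_l$ converges to a matrix $h$ with coefficients in $K\langle \epsilon \rangle$, and $h=1$ at $\epsilon=0$. From $h_{l+r}=\Phi \sigma(h_l) T(\Phi)^{-1}$ we get $\Phi \sigma(h)=h\, T(\Phi)$. Hence $\sigma(Y h)=Y h\, T(\Phi)$.

Since $L/K$ is separable, $T$ extends uniquely to a homomorphism $L \to L[[\epsilon]]$ that is the identity modulo $\epsilon$. Its linear term is the derivation $d/d\varpi$. We also have $\sigma(T(Y))=T(Y) T(\Phi)$. Thus $T(Y)(Y h)^{-1}$ is fixed by $\sigma$, and has coefficients in $\BF_p$. Setting $\epsilon=0$ gives $T(Y)=Y h$. As the coefficients of $Y$ generate the $K$-algebra $L$, it follows that $T(L) \subset L\langle \epsilon \rangle$.

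Let $\pi$ be a uniformizer of $L$. Then $T(\pi)$ is integral over $T(\CO_K)$, so $v(T(\pi)) \ge 0$. The linear term gives $v(d \pi/d \varpi)+m \ge 0$. Finally, $\mathfrak D$ is generated by $d \varpi/d \pi$.
\end{proof}

\section{The Coxeter element and its defect}

\subsection{}\label{schedule} Let $w=r_c r_s r_1 r_2 r_3$ if $p=2$ and $w=r_c r_1 r_2$ if $p=3$. This is a Coxeter element of the affine Weyl group. It is convenient to place the letters of the infinite word $w w w \cdots$ on the positive real line.

A {\it schedule} is a family $(\tau_i)_{i \in I}$ of distinct positive real numbers in the interval $[\tau_c, p \tau_c)$ that increase along each arm. The numbers $p^k \tau_i$ with $k \in \BZ$ are the {\it times of $i$}. Let $\tau>0$ be a number that is not a time. For a vertex $a$, let $\tau_a^+$ be the first time of its orbit after $\tau$. Define a linear form $\lambda_\tau: Q \to \BZ$ by
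$$\lambda_\tau(\alpha_a)=\delta_a-\sum_{b \sim a;\ \tau_b^+<\tau_a^+} \delta_b.$$
It is $\theta$-invariant, it is constant between consecutive times, and $\lambda_{p \tau}=\lambda_\tau$. Moreover $\lambda_\tau(\delta)=(\delta, \delta)/2=0$.

Let $\lambda$ be the form $\lambda_\tau$ for $\tau$ just below $\tau_c$. It does not depend on the schedule. Its value is $\delta_c$ on $\alpha_c$, is $-1$ on the simple roots of the long arms, and is $-2$ on $\alpha_s$.

\begin{lemma}\label{cross}
Let $i \in I$ and $a \in i$.

(1) Let $\lambda^-$ and $\lambda^+$ be the forms just below and just above a time of $i$. Then $\lambda^-(\alpha_a)=\delta_a$ and $\lambda^+=\lambda^- \circ r_i$.

(2) For $b \sim a$, let $\tau'_b$ be the time of the orbit of $b$ in $(\tau_i, p \tau_i)$. Then for $k \in \BZ$,
$$\int_0^{p^k \tau_i} \lambda_\tau(\alpha_a)\, d \tau=\frac{p^k}{p-1} \Big((p+1) \delta_a \tau_i-\sum_{b \sim a} \delta_b \tau'_b\Big).$$
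\end{lemma}

\begin{proof}
(1) On passing upwards through a time of $i$, the number $\tau_a^+$ changes from the smallest of all to the largest. So the value on $\alpha_a$ changes from $\delta_a$ to $\delta_a-\sum_{b \sim a} \delta_b=-\delta_a$. For $b \notin i$, the value on $\alpha_b$ increases by $\sum_{a' \in i,\, a' \sim b} \delta_{a'}$. This is the effect of $r_i$.

(2) Let $J(y)=\int_0^y \lambda_\tau(\alpha_a)\, d \tau$. Then $J(p y)=p J(y)$. By definition,
$$J(p \tau_i)-J(\tau_i)=(p-1) \delta_a \tau_i-\sum_{b \sim a} \delta_b(\tau'_b-\tau_i),$$
and the formula follows from $\sum_{b \sim a} \delta_b=2 \delta_a$.
\end{proof}

We recover the following special case of \cite{Sp}.

\begin{proposition}\label{straight}
For every $k \ge 1$, the word $w^k$ in the simple reflections is reduced.
\end{proposition}

\begin{proof}
Write the word as $s_{a_1} s_{a_2} \cdots$ and put $\beta_j=s_{a_1} \cdots s_{a_{j-1}}(\alpha_{a_j})$. By Lemma \ref{cross} (1), $\lambda(\beta_j)=\delta_{a_j}>0$ for all $j$. If the word were not reduced, the first negative root $\beta_j$ would equal $-\beta_{j'}$ for some $j'<j$. This is impossible.
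\end{proof}

\subsection{} We need upper bounds for the forms $\lambda_\tau$.

\begin{proposition}\label{bound}
Let $\tau>0$ be a number that is not a time.

(1) For every root $\gamma$ we have $\lambda_\tau(\gamma) \le \delta_c$. If equality holds, then $\gamma$ is real and $\theta(\gamma)=\gamma$.

(2) For every weight $\gamma$ of $\End(V)[z^{\pm 1}]$ we have $\lambda_\tau(\gamma) \le 2(\delta_c-1)$.
\end{proposition}

\begin{proof}
The $r_i$ commute with $\theta$ and preserve both sets of weights. By Lemma \ref{cross} (1), it suffices to treat $\lambda$.

The vertices other than $c$ span a subsystem of type $A_3 A_3 A_1$ or $A_2 A_2 A_2$, of full rank in $Q/\BZ\delta$. The form $\lambda$ is $-\rho^\vee$ on each long arm and $-2 \rho^\vee$ on the short arm. So on an irreducible representation of one factor, it attains its maximum at a unique weight. We denote representations by their dimensions and do not distinguish them from their duals. The maximum is $\frac 32$ on $\mathbf 4$ and $2$ on $\mathbf 6$ for $A_3$, it is $1$ on $\mathbf 2$ for $A_1$, and it is $1$ on $\mathbf 3$ for $A_2$.

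(1) Let $k$ be the coefficient of $\alpha_c$ in $\gamma$. If $\delta_c$ divides $k$, then modulo $\delta$, $\gamma$ is zero or a root of the subsystem, and $\lambda(\gamma) \le \delta_c-1$. Otherwise the roots with coefficient $k$ are real, and correspond bijectively to the weights of
$$\mathbf 4 \otimes \mathbf 4 \otimes \mathbf 2 \ \ (p=2,\ k \text{ odd}), \quad \mathbf 6 \otimes \mathbf 6 \otimes \mathbf 1 \ \ (p=2,\ k \text{ even}), \quad \mathbf 3 \otimes \mathbf 3 \otimes \mathbf 3 \ \ (p=3).$$
In each case the maximum of $\lambda$ is $\delta_c$, and it is attained at a unique root. Since $\theta$ preserves $k$ and $\lambda$, it fixes this root.

(2) For $p=2$, the summands of $V$ are $\mathbf 6 \otimes \mathbf 1 \otimes \mathbf 2$, $\mathbf 1 \otimes \mathbf 6 \otimes \mathbf 2$ and two of the form $\mathbf 4 \otimes \mathbf 4 \otimes \mathbf 1$, as one sees by restricting through $D_6 A_1$. For $p=3$, they are $\mathbf 3 \otimes \mathbf 3 \otimes \mathbf 1$ and its two cyclic permutations. Thus $|\lambda| \le \delta_c-1$ on the weights of $V$.
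\end{proof}

\section{The towers}

\subsection{} From now on $F=\BF_p(x)$. For an orbit $j \in \{1, 2, 3\}$ on the long arms, put $t_j=x^{p^j}-x$. If $p=2$, put
$$t_c=\frac{x^2+x}{(x^2+x+1)^2 (x^3+x+1)^2}, \qquad t_s=x^2+x,$$
$$\Phi=u_c(t_c)\, u_s(t_s)\, u_1(t_1)\, u_2(t_2)\, u_3(t_3).$$
If $p=3$, put
$$t_c=\frac{x^2-1}{x^9}, \qquad \Phi=u_c(t_c)\, u_1(t_1)\, u_2(t_2).$$
Let $F_n$ be the extensions of $F$ attached to $\Phi$ in \S\ref{lang}. Let $S$ be the set of zeros of $t_c$. It consists of the three rational places $0, 1, \infty$ if $p=2$, and $1, -1, \infty$ if $p=3$.

\begin{proposition}\label{split}
The extension $F_n/F$ is unramified outside the poles of $t_c$, and the places in $S$ split completely.
\end{proposition}

\begin{proof}
Consider an arm with $k-1$ vertices. Let $e_1, \ldots, e_k$ be the standard basis of $\BZ^k$, and let $M_j$ be the matrix unit that sends $e_j$ to $e_{j+1}$. The arm defines a homomorphism $SL_k(R) \to G(R[z^{\pm 1}])$ that sends $1+t M_j$ to $1+t E_a$, where $a$ is the vertex of the arm at distance $j$ from $c$. It maps lower unitriangular matrices into $G(R[z])$.

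Let $H_d$ be the complete symmetric polynomial of degree $d$, with $H_d=0$ for $d<0$. Let $b_k \in SL_k(\BZ[x])$ be the lower unitriangular matrix with $(i, j)$-entry $H_{i-j}(x, x^p, \ldots, x^{p^{j-1}})$. Its first column is $(1, x, \ldots, x^{k-1})$. The identity
$$H_d(y_1, \ldots, y_j)-H_d(y_0, \ldots, y_{j-1})=(y_j-y_0) H_{d-1}(y_0, \ldots, y_j)$$
shows that
$$b_k(x^p)=b_k(x) \Big(1+\sum_{j=1}^{k-1} (x^{p^j}-x) M_j\Big)=b_k(x) \prod_{j=1}^{k-1} \big(1+(x^{p^j}-x) M_j\big),$$
where the product is taken in increasing order of $j$.

Let $b$ be the product of the images of these matrices for the three arms. Different arms commute. Reducing modulo $p$, we get $\Phi=u_c(t_c) b^{-1} \sigma(b)$. By \S\ref{lang} (a), we may replace $\Phi$ by
$$\Phi'=b \Phi \sigma(b)^{-1}=1+t_c\, b E_c b^{-1}, \qquad \text{ with } \ \Phi'^{-1}=1-t_c\, b E_c b^{-1}.$$

Over $\BQ$, the vector $E_c$ generates the tensor product of the standard representations of the three special linear groups, and corresponds to $e_1 \otimes e_1 \otimes e_1$. So the coefficients of $b E_c b^{-1}$ are polynomials in $x$ of degree at most $3+3+1=7$ if $p=2$, and at most $2+2+2=6$ if $p=3$. On the other hand, $t_c$ vanishes at $\infty$ to order $8$ and $7$ respectively. Hence $\Phi'$ and its inverse are regular outside the poles of $t_c$, and $\Phi'=1$ at each place in $S$. We conclude by \S\ref{lang} (b).
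\end{proof}

\begin{proposition}\label{infinite}
The degree $[F_n: F]$ tends to infinity.
\end{proposition}

\begin{proof}
Let $P$ be a place of degree $4$. It is neither a zero nor a pole of any $t_i$. Let $\Psi \in G(\BF_{p^4}[z])$ be the value of $\Phi \sigma(\Phi) \sigma^2(\Phi) \sigma^3(\Phi)$ at $P$. The reduction $\bar Y$ of $Y$ at a place above $P$ satisfies $\sigma^4(\bar Y)=\bar Y \Psi$. So the order of $\Psi$ modulo $z^n$ divides the residue degree of $P$ in $F_n$. It suffices to show that $\Psi$ has infinite order.

Let $\mathcal I \subset G(\overline\BF_p((z^{-1})))$ be the Iwahori subgroup attached to the negative affine roots. For a constant $t \ne 0$ we have $1+t E_a \in \mathcal I s_a \mathcal I$. Double cosets multiply along reduced words. Thus Proposition \ref{straight} gives $\Psi^k \in \mathcal I w^{4 k} \mathcal I$, and $\Psi^k \ne 1$ for all $k \ge 1$.
\end{proof}

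\section{The ramification at the poles}

\subsection{}\label{data} Let $P$ be a pole of $t_c$ and $\xi \in \overline\BF_p$ a point above it. We use \S\ref{taylor} with $\varpi=x-\xi$. The following table records the orders of the $t_i$. It also defines a schedule $(\tau_i)$ and numbers $\nu_i$, $B_i$ and $d_P=\max_i(B_i+\nu_i)$.

\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|ccccc|c}
P & i & c & s & 1 & 2 & 3 & d_P \\ \hline
& -v(t_i) & 2 & 0 & 0 & -1 & 0 & \\
x^2+x+1 & \tau_i & 6/7 & 8/7 & 1 & 15/14 & 10/7 & 7/2 \\
(p=2) & \nu_i & 0 & 0 & 0 & 1 & 0 & \\
& B_i & 24/7 & 24/7 & 3 & 5/2 & 20/7 & \\ \hline
& -v(t_i) & 2 & 0 & 0 & 0 & -1 & \\
x^3+x+1 & \tau_i & 1 & 4/3 & 11/9 & 3/2 & 5/3 & 4 \\
(p=2) & \nu_i & 0 & 0 & 0 & 0 & 1 & \\
& B_i & 4 & 4 & 11/3 & 15/4 & 3 & \\ \hline
& -v(t_i) & 9 & & -1 & -1 & & \\
x & \tau_i & 17/4 & & 11/2 & 31/4 & & 12 \\
(p=3) & \nu_i & -1 & & 1 & 1 & & \\
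& B_i & 51/4 & & 11 & 31/3 & &
\end{array}
\]

\begin{lemma}\label{orders}
Let $i \in I$.

(1) For $k \ge 0$, we have $-v(t_i^{p^k})=\int_0^{p^k \tau_i} \lambda_\tau(\alpha_i)\, d\tau$.

(2) If $m \ge 2$, then $v(T(t_i)/t_i-1) \ge m-\nu_i$.
\end{lemma}

\begin{proof}
(1) We apply Lemma \ref{cross} (2), and may take $k=0$. If $p=2$, the integrals for $i=c, s, 1, 2, 3$ are
$$12 \tau_c-2 \tau_s-6 \tau_1, \quad 6 \tau_s-8 \tau_c, \quad 9 \tau_1-8 \tau_c-2 \tau_2, \quad 6 \tau_2-6 \tau_1-\tau_3, \quad 3 \tau_3-4 \tau_2.$$
If $p=3$, the integrals for $i=c, 1, 2$ are
$$6 \tau_c-3 \tau_1, \qquad (8 \tau_1-9 \tau_c-\tau_2)/2, \qquad 2 \tau_2-3 \tau_1.$$
Substituting the schedule gives the row $-v(t_i)$ of the table.

(2) By \eqref{integral}, the valuation is at least $m$ for a unit and at least $m-1$ for a uniformizer. This covers $i \ne c$. If $p=2$, then $t_c$ is a unit times $\varpi^{-2}$, and $T(\varpi^2)/\varpi^2-1=(\epsilon/\varpi)^2$ has valuation $2 m-2 \ge m$. If $p=3$, then $T(x^2-1)-(x^2-1)=2 x \epsilon+\epsilon^2$ has valuation $m+1$, and $T(x^9)/x^9-1=(\epsilon/x)^9$ has valuation $9 m-9 \ge m+1$.
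\end{proof}

\subsection{} A {\it path from $i \in I$} assigns a positive root $\gamma(\tau)$ to each $\tau \in (0, \tau_i)$ that is not a time, subject to the following conditions. Just below $\tau_i$, it is a simple root $\alpha_a$ with $a \in i$. It is constant between consecutive times. When $\tau$ passes downwards through a time of $j$, it increases by $\sum_{a \in j} m_a \alpha_a$ for some integers $m_a \ge 0$. The {\it value} of the path at $\tau$ is $\lambda_\tau(\gamma(\tau))$.

Put $\kappa_i=\delta_c$ if the orbit $i$ is a single vertex, and $\kappa_i=\delta_c-1$ otherwise.

\begin{proposition}\label{path}
For each $i \in I$ there is a number $y_i \in (0, \tau_i)$ such that every path from $i$ satisfies
$$\kappa_i y_i+\int_{y_i}^{\tau_i} \lambda_\tau(\gamma(\tau))\, d \tau \le B_i.$$
\end{proposition}

\begin{proof}
Applying $\theta$, we may assume that the path starts at $\alpha_i$. By Lemma \ref{cross} (1), its initial value is $\delta_i$, and a step from $\gamma$ to $\gamma'=\gamma+\sum_{a \in j} m_a \alpha_a$ changes the value by
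\[\tag{a} \delta_j \sum_{a \in j} \big(m_a+(\gamma, \alpha_a)\big).\]
Suppose that $\gamma$ is real of height at most $8$. Then $(\gamma, \alpha_a) \ge -1$, since otherwise $\gamma+\alpha_a$ would be a multiple of $\delta$. The inequality $(\gamma', \gamma') \le 2$ reads $\sum_a m_a(m_a+(\gamma, \alpha_a)) \le 0$. It follows that $\gamma'$ is real and that

(b) $m_a \in \{0, 1\}$, and $m_a=1$ only if $(\gamma, \alpha_a)=-1$. In particular, the value can increase only if $(\gamma, \alpha_a)>0$ for some $a \in j$.

The interval $(\tau_i/p, \tau_i)$ contains exactly one time of each $j \ne i$. When we reach it, no vertex of $j$ is in the support of $\gamma$. So by (b), all coefficients of $\gamma$ remain $0$ or $1$ on this interval, and the value remains at most $\delta_i$. The choice $y_i=\tau_i/p$ therefore gives the bound $(\kappa_i+(p-1) \delta_i) \tau_i/p$. This equals $B_i$, except in the two cases below, where we follow the path further. In both cases $\kappa_i=3$.

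\smallskip

{\it Case 1: $P=x^3+x+1$ and $i=3$.} We take $y_i=1/2$. The times between $\tau_3=5/3$ and $1/2$ are
$$\tfrac 32,\ \tfrac 43,\ \tfrac{11}{9},\ 1,\ \tfrac 56,\ \tfrac 34,\ \tfrac 23,\ \tfrac{11}{18}, \quad \text{ for the orbits } \quad 2,\ s,\ 1,\ c,\ 3,\ 2,\ s,\ 1.$$
By (b), there are four possible roots just below the time $1$. We list them with their values, followed by the upper bounds that (a) and (b) give after each of the next four steps.
\[
\begin{array}{l|r|rrrr}
\text{root} & \text{value} & 3 & 2 & s & 1 \\ \hline
\alpha_3 & -1 & 1 & 1 & 1 & 1 \\
\alpha_2+\alpha_3 & -2 & -1 & 1 & 1 & 1 \\
\alpha_1+\alpha_2+\alpha_3 & -3 & -2 & -2 & -2 & 1 \\
\alpha_c+\alpha_1+\alpha_2+\alpha_3 & 1 & 2 & 2 & 2 & 2
\end{array}
\]
So the value is at most $1$ on $(\frac 56, \frac 53)$ and at most $2$ on $(\frac 12, \frac 56)$. We obtain the bound $\frac 32+\frac 56+\frac 23=3$.

\smallskip

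{\it Case 2: $P=x^2+x+1$ and $i=2$.} We measure $\tau$ in units of $1/28$, so that $\tau_2=30$, and take $y_i=10$. The times in between are
$$28,\ 24,\ 20,\ 16,\ 15,\ 14,\ 12, \quad \text{ for the orbits } \quad 1,\ c,\ 3,\ s,\ 2,\ 1,\ c.$$
There are six possible roots just below the time $20$, and the table is as follows.
\[
\begin{array}{l|r|rrrr}
\text{root} & \text{value} & s & 2 & 1 & c \\ \hline
\alpha_2 & -2 & -2 & 2 & 2 & 2 \\
\alpha_1+\alpha_2 & -3 & -3 & -1 & 2 & 2 \\
\alpha_c+\alpha_1+\alpha_2 & 1 & 1 & 3 & 3 & 3 \\
\alpha_2+\alpha_3 & -1 & -1 & 1 & 1 & 1 \\
\alpha_1+\alpha_2+\alpha_3 & -2 & -2 & -2 & 1 & 1 \\
\alpha_c+\alpha_1+\alpha_2+\alpha_3 & 2 & 2 & 2 & 2 & 2
\end{array}
\]
In the third and sixth rows, the last step can raise the value only if neither $\alpha_s$ nor $\theta(\alpha_1)$ was added. These two omissions lower the value by $5$, and the last step then raises it by $4$.

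In the third row the value is at most $1$ on $(15, 20)$ and at most $3$ on $(10, 15)$. In the other rows it is at most $2$ throughout. So the integral over $(10, 20)$ is at most $20$ units, as is the integral over $(20, 30)$. We obtain the bound $(30+20+20)/28=5/2$.
\end{proof}

\subsection{} The factor $u_s(t_s)$ commutes with the factors on the long arms. So $\Phi$ is the product of the $u_i(t_i)$ in increasing order of $\tau_i$. We define $\phi_l$ and $\Pi_l$ from this factorization as in Proposition \ref{different}. Thus
$$\phi_l=u_{i_l}(f_l), \qquad f_l=t_{i_l}^{q_l},$$
where $q_l$ is a power of $p$, and the times $\eta_l=q_l \tau_{i_l}$ increase with $l$. The main estimate is the following.

\begin{proposition}\label{growth}
For $l \ge 1$, $i=i_l$ and $k \ge 1$, we have
$$v\big(f_l^k\, \Pi_{l-1} X_i^{(k)} \Pi_{l-1}^{-1}\big) \ge -k q_l B_i.$$
\end{proposition}

\begin{proof}
Put $m_l=k$. The matrix is the sum, over $m_1, \ldots, m_{l-1} \ge 0$, of the terms
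$$f_1^{m_1} \cdots f_l^{m_l}\ D_{i_1}^{(m_1)} \cdots D_{i_{l-1}}^{(m_{l-1})}(X_i^{(k)}).$$
Fix a term that is nonzero in characteristic $p$. By Lemma \ref{orders} (1),
$$-v(f_1^{m_1} \cdots f_l^{m_l})=\int_0^{\eta_l} \Lambda(\tau)\, d \tau, \qquad \text{ where } \ \Lambda(\tau)=\sum_{j \le l;\ \eta_j>\tau} m_j \lambda_\tau(\alpha_{i_j}).$$
We bound $\Lambda$ in two ways.

(a) {\it We have $\Lambda(\tau) \le k \kappa_i$ for every $\tau<\eta_l$ that is not a time.}

Let $D$ be the ordered product of those $D_{i_j}^{(m_j)}$ with $j<l$ and $\eta_j>\tau$, and let $Z=D(X_i^{(k)}) \in \End(V)[z]$. The remaining operators are integral, so $Z$ is nonzero modulo $p$. As $\lambda_\tau$ is $\theta$-invariant, it takes the value $\Lambda(\tau)$ on every weight occurring in $Z$. If $k \ge 2$, then (a) follows from Proposition \ref{bound} (2). If $k=1$, then $Z \in \fn$, and $\Lambda(\tau) \le \delta_c$ by Proposition \ref{bound} (1).

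It remains to exclude the case where $k=1$, the orbit $i$ has $p$ elements, and $\Lambda(\tau)=\delta_c$. Choose $a \in i$ and put $Z_0=D(E_a) \in \fn \cap \End(V)[z]$. Then
$$Z=Z_0+\theta(Z_0)+\cdots+\theta^{p-1}(Z_0).$$
Let $\gamma$ be a weight occurring in $Z$. By Proposition \ref{bound} (1), it is a real root fixed by $\theta$. So $\theta(E_\gamma)=\zeta E_\gamma$ with $\zeta \in \BQ$ and $\zeta^p=1$. The component of $Z_0$ of weight $\gamma$ is an integer multiple of $E_\gamma$. That of $Z$ is obtained by multiplying it by $1+\zeta+\cdots+\zeta^{p-1} \in \{0, p\}$. Hence $Z$ vanishes modulo $p$, a contradiction. This proves (a).

(b) {\it The function $\tau \mapsto \Lambda(q_l \tau)$ is the sum of the values of $k$ paths from $i$.}

The matrix $X_i^{(k)}$ is a sum of products $E_{a_1} \cdots E_{a_k}$ with $a_r \in i$. By the Leibniz rule, for one such product there are decompositions $m_j=m_{j, 1}+\cdots+m_{j, k}$, for $j<l$, with
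$$D_{i_1}^{(m_{1, r})} \cdots D_{i_{l-1}}^{(m_{l-1, r})}(E_{a_r}) \ne 0 \qquad \text{ for } 1 \le r \le k.$$
For each $r$, apply these operators one at a time. After each one, keep a homogeneous component that is not killed by the product of the remaining operators. These components lie in $\fn$, so their weights are positive roots. They define a path from $i$ once all times are divided by $q_l$; at the times before $\eta_1$ we add nothing. The values of these $k$ paths add up to $\Lambda(q_l \tau)$, which proves (b).

We now use (a) on $(0, q_l y_i)$ and (b) on $(q_l y_i, \eta_l)$. By Proposition \ref{path}, the integral of $\Lambda$ is at most $k q_l B_i$.
\end{proof}

\begin{theorem}\label{local}
Let $P$ be a pole of $t_c$ and let $P'$ be a place of $F_n$ above $P$, with ramification index $e(P'|P)$. Then the different exponent of $P'$ over $P$ is at most $d_P\, e(P'|P)$.
\end{theorem}

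\begin{proof}
The different and the ramification index do not change when we pass to $K=\overline\BF_p((x-\xi))$. Let $m>d_P$. For $l \ge 1$ and $i=i_l$, we have $\phi_l T(\phi_l)^{-1}=u_i(f_l-T(f_l))$. Therefore
$$\Pi_{l-1}\, \phi_l\, T(\phi_l)^{-1}\, \Pi_{l-1}^{-1}-1=\sum_{k \ge 1} \Big(1-\frac{T(t_i)}{t_i}\Big)^{k q_l} f_l^k\, \Pi_{l-1} X_i^{(k)} \Pi_{l-1}^{-1}.$$
By Lemma \ref{orders} (2) and Proposition \ref{growth}, the $k$-th term has valuation at least
$$k q_l(m-\nu_i-B_i) \ge q_l(m-d_P).$$
This tends to infinity with $l$. By Proposition \ref{different}, the different has valuation at most $m$. Now let $m$ tend to $d_P$.
\end{proof}

\subsection{} We can now prove the theorems of the introduction.

\begin{proof}[Proof of Theorems \ref{tower} and \ref{main}]
By Proposition \ref{split}, the three places in $S$ split completely in $F_n$. So the constant field of $F_n$ is $\BF_p$, and $F_n$ has at least $3 [F_n: F]$ rational places. The degrees are unbounded by Proposition \ref{infinite}. By Proposition \ref{split}, Theorem \ref{local} and the Riemann--Hurwitz formula,
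$$\frac{2 g_n-2}{[F_n: F]} \le -2+\sum_P d_P \deg P=\begin{cases} -2+\frac 72 \cdot 2+4 \cdot 3=17, & \text{ if } p=2; \\ -2+12=10, & \text{ if } p=3. \end{cases}$$
This proves Theorem \ref{tower}.

The number of rational places of $F_n$ tends to infinity, and hence so does $g_n$, by the Weil bound. This number is at least $\frac{6}{17}(g_n-1)$ if $p=2$, and at least $\frac 35 (g_n-1)$ if $p=3$. Theorem \ref{main} follows.
\end{proof}

\begin{thebibliography}{BBGS}

\bibitem[AS]{AS} A. Abbes and T. Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. \textbf{124} (2002), 879--920.

\bibitem[An]{An} G. Anderson, \emph{$t$-motives}, Duke Math. J. \textbf{53} (1986), 457--502.

\bibitem[AM]{AM} B. Angl\`es and C. Maire, \emph{A note on tamely ramified towers of global function fields}, Finite Fields Appl. \textbf{8} (2002), 207--215.

\bibitem[BBGS]{BBGS} A. Bassa, P. Beelen, A. Garcia and H. Stichtenoth, \emph{Towers of function fields over non-prime finite fields}, Mosc. Math. J. \textbf{15} (2015), 1--29.

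\bibitem[BR]{BR} A. Bassa and C. Ritzenthaler, \emph{Good recursive towers over prime fields exist}, Math. Ann. \textbf{378} (2020), 599--604.

\bibitem[Be]{Be} P. Beelen, \emph{A survey on recursive towers and Ihara's constant}, arXiv:2203.03310.

\bibitem[DR]{DR} V. Dlab and C. M. Ringel, \emph{Indecomposable representations of graphs and algebras}, Mem. Amer. Math. Soc. \textbf{6} (1976), no. 173.

\bibitem[DV]{DV} V. Drinfeld and S. Vl\u adu\c t, \emph{Number of points of an algebraic curve}, Funct. Anal. Appl. \textbf{17} (1983), 53--54.

\bibitem[DM]{DM} I. Duursma and K.-H. Mak, \emph{On lower bounds for the Ihara constants $A(2)$ and $A(3)$}, Compos. Math. \textbf{149} (2013), 1108--1128.

\bibitem[Fo]{Fo} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\BZ$}, Invent. Math. \textbf{81} (1985), 515--538.

\bibitem[GS]{GS} A. Garcia and H. Stichtenoth, \emph{A tower of Artin--Schreier extensions of function fields attaining the Drinfeld--Vladut bound}, Invent. Math. \textbf{121} (1995), 211--222.

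\bibitem[HM]{HM} F. Hajir and C. Maire, \emph{Asymptotically good towers of global fields}, European Congress of Mathematics (Barcelona, 2000), Vol. II, Birkh\"auser, 2001, 207--218.

\bibitem[He]{He} X. He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. (2) \textbf{179} (2014), 367--404.

\bibitem[HN]{HN} X. He and S. Nie, \emph{Minimal length elements of extended affine Weyl groups}, Compos. Math. \textbf{150} (2014), 1903--1927.

\bibitem[Ih]{Ih} Y. Ihara, \emph{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 721--724.

\bibitem[Ka]{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem[Ku]{Ku} T. Kuhnt, \emph{Generalizations of Golod--Shafarevich and applications}, Ph.D. thesis, University of Illinois at Urbana-Champaign, 2002.

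\bibitem[La]{La} S. Lang, \emph{Algebraic groups over finite fields}, Amer. J. Math. \textbf{78} (1956), 555--563.

\bibitem[NX]{NX} H. Niederreiter and C. Xing, \emph{Towers of global function fields with asymptotically many rational places and an improvement on the Gilbert--Varshamov bound}, Math. Nachr. \textbf{195} (1998), 171--186.

\bibitem[Se]{Se} J.-P. Serre, \emph{Rational points on curves over finite fields}, Documents Math\'ematiques \textbf{18}, Soc. Math. France, 2020.

\bibitem[Sp]{Sp} D. Speyer, \emph{Powers of Coxeter elements in infinite groups are reduced}, Proc. Amer. Math. Soc. \textbf{137} (2009), 1295--1302.

\bibitem[Te]{Te} A. Temkine, \emph{Hilbert class field towers of function fields over finite fields and lower bounds for $A(q)$}, J. Number Theory \textbf{87} (2001), 189--210.

\bibitem[TVZ]{TVZ} M. Tsfasman, S. Vl\u adu\c t and Th. Zink, \emph{Modular curves, Shimura curves, and Goppa codes, better than Varshamov--Gilbert bound}, Math. Nachr. \textbf{109} (1982), 21--28.

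\bibitem[XY]{XY} C. Xing and S. L. Yeo, \emph{Algebraic curves with many points over the binary field}, J. Algebra \textbf{311} (2007), 775--780.

\bibitem[Zi]{Zi} Th. Zink, \emph{Degeneration of Shimura surfaces and a problem in coding theory}, Fundamentals of Computation Theory, Lecture Notes in Comput. Sci. \textbf{199}, Springer, 1985, 503--511.

\end{thebibliography}

\end{document}
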